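\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{B_2^n}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\scalar}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal Regular Positions of Symmetric Convex Bodies and the Sharp Random Quotient-of-Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
E.~Milman and Yifrach showed that every origin-symmetric convex body has a position in which random sections of the body and of its polar satisfy Pisier's $\alpha$-regular estimates, with constant $C(\alpha-1/2)^{-1/2}$. We improve the constant to $C(\alpha-1/2)^{-1/4}$, which is optimal. As a consequence, in a suitable position a random quotient of a subspace of codimension $k$ is within $C\min\{\sqrt n,\frac nk\sqrt{\log(en/k)}\}$ of Euclidean. We prove a matching lower bound, which answers a question of the same authors in the negative. We also obtain the conjectured estimate $MM^*\le C\sqrt{\log n}$ for symmetric bodies. Starting from a recent position of Paouris and Pathak, the proof separates the long vectors of the body from those of its polar, using Gaussian channels, transportation and a fixed-point theorem.
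\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be an origin-symmetric convex body and $K^\circ$ its polar. A \emph{position} of $K$ is an invertible linear image of it. We write $\B$ for the Euclidean ball, $R(K)$ for the out-radius of $K$, and $G_{n,m}$ for the Grassmannian with its Haar probability measure. The letters $c,C$ stand for positive universal constants.

Refining V.~Milman's $M$-position \cite{M86}, Pisier \cite{P89} found for each $\alpha>1/2$ a position in which $K$ and $K^\circ$ have, for every $k$, a section of codimension $k-1$ and radius at most $P_\alpha(n/k)^\alpha$. E.~Milman and Yifrach \cite{MY} constructed a position $\bar K_\alpha$ in which most sections have this property:
\begin{equation}\label{eq:typical}
\mathbb P\Big(R(L\cap F)>\bar P_\alpha\Big(\frac nk\Big)^{\alpha}\Big)\le e^{-ck}
\qquad\forall L=\bar K_\alpha,\bar K_\alpha^\circ,\quad\forall k=1,\dots,n,
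\end{equation}
where $F$ is uniform in $G_{n,n-k+1}$. They call this an \emph{$\alpha$-regular $P$-typical-position}. In both works the constant is $C(\alpha-1/2)^{-1/2}$ as $\alpha\to1/2$.

Recently, Paouris and Pathak \cite{PP} found a single position in which the random radii are at most $C\sqrt{(n/k)\log(en/k)}$ for all $k$, with no symmetry assumption. This is optimal under their normalization of the volume. For a prescribed $\alpha$ it again gives the order $(\alpha-1/2)^{-1/2}$ in (\ref{eq:typical}).

\subsection{The optimal $P$-typical-position}

Our main result determines the order of $\bar P_\alpha$.

\begin{theorem}\label{thm:main1}
For every $\alpha\in(1/2,1]$, every origin-symmetric convex body has a position satisfying (\ref{eq:typical}) with
\[
\bar P_\alpha\le C(\alpha-1/2)^{-1/4}.
\]
Up to the value of $C$, this bound cannot be improved.
\end{theorem}

By Carl's theorem \cite[Theorem 5.2]{Pbook}, the constant in Pisier's regular entropy estimates improves in the same way.

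\subsection{Relation to the $MM^*$-estimate}

Let $G$ be a standard Gaussian vector, $h_K$ the support function, and $\ell^*(K)=\E h_K(G)$. Theorem \ref{thm:main1} is derived from an estimate on Gaussian widths.

\begin{theorem}\label{thm:width}
For every $\eps\in(0,1/2]$, every origin-symmetric convex body in $\R^n$ has a position $\bar K$ such that
\[
\ell^*(\bar K\cap\rho\B),\ \ell^*(\bar K^\circ\cap\rho\B)\le C\eps^{-1/4}\rho^{\eps}\sqrt n\qquad\forall\rho\ge1 .
\]
\end{theorem}

Let $M(K)$ and $M^*(K)$ be the averages of $\norm{\cdot}_K$ and $h_K$ over the sphere. Figiel--Tomczak-Jaegermann \cite{FT} and Pisier \cite{P81} showed that $MM^*\le C\log(en)$ in some position, and Pisier obtained $C\sqrt{\log(en)}$ for lattices. Bizeul \cite{B}, continuing work with Klartag \cite{BK}, and Paouris--Pathak \cite{PP} extended the logarithmic bound to non-symmetric bodies. In that class it is attained by the simplex \cite{BLPS}. For symmetric bodies the square root has been conjectured; see \cite[p.~207]{AS} and \cite{B,PP}. Theorem \ref{thm:width} confirms this.

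\begin{corollary}\label{cor:MM}
Every origin-symmetric convex body in $\R^n$ has a position $\bar K$ with $M(\bar K)M^*(\bar K)\le C\sqrt{\log(en)}$.
\end{corollary}

\subsection{Random Quotient-of-Subspace Theorem}

V.~Milman's theorem \cite{M85} says that every $n$-dimensional normed space has a quotient of a subspace of codimension $k$ whose distance to Euclidean is bounded in terms of $n/k$. The best known bound is $C\frac nk\log\frac{en}k$, both for existence \cite[Theorem 8.4]{Pbook} and for random subspaces \cite{MY,PP}. Put
\[
\mathcal D(n,k):=\min\Big\{\sqrt n,\ \frac nk\sqrt{\log\frac{en}{k}}\Big\}.
\]
We write $P_F$ for orthogonal projection onto $F$. For a body $L$ in a subspace, $d_G(L)$ is the ratio of its out-radius to its in-radius.

\begin{theorem}\label{thm:main2}
Let $K\subset\R^n$ be an origin-symmetric convex body and $1\le k\le n/2$. Let $F\supset E$ be a Haar-distributed flag with $\dim F=n-k+1$ and $\dim E=n-2k+2$. There is a position $\bar K$ of $K$ in which each of the inequalities
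\[
d_G\big((P_F\bar K)\cap E\big)\le C\mathcal D(n,k),\qquad d_G\big(P_E(\bar K\cap F)\big)\le C\mathcal D(n,k)
\]
holds with probability at least $1-2e^{-ck}$.
\end{theorem}

It was asked in \cite{MY} whether $n/k$ may be replaced by $\sqrt{n/k}$ in results of this kind. It may not, even when the subspaces are chosen freely.

\begin{theorem}\label{thm:lower}
For all $1\le k<n$ there is an $n$-dimensional normed space $X$ such that every quotient $Y$ of a subspace of $X$ with $\dim Y\ge n-k$ satisfies $d_{BM}(Y,\ell_2^{\dim Y})\ge c\,\mathcal D(n,k)$.
\end{theorem}

Section \ref{sec:prelim} lists the results we use. Apart from Theorem \ref{thm:PP}, which comes from the preprint \cite{PP}, they are classical. Section \ref{sec:overlap} contains the main new ingredient, an overlap estimate for two Lipschitz families of matrices. In Section \ref{sec:split} it is used to show that the long vectors contributing to the widths of $K$ and $K^\circ$ occupy almost orthogonal subspaces. Section \ref{sec:position} rescales these subspaces; as in \cite{MY}, the position comes from a fixed-point theorem. Theorems \ref{thm:main2} and \ref{thm:lower} are proved in Section \ref{sec:QS}.

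\section{Preliminaries}\label{sec:prelim}

For an $n\times n$ matrix $M$, $\norm M$ is the operator norm and $\norm M_p$ the Schatten norm. We call $M$ a contraction if $\norm M\le1$. We write $u\otimes v=uv^T$ and $\PP=\{P:0\preceq P\preceq I\}$. All Gaussian vectors are standard.

\subsection{Widths and metric projections}

Set
\[
w_K(M,r):=n^{-1/2}\,\E h_{K\cap r\B}(MG).
\]
This is a seminorm in $M$, non-decreasing in $r$, and at most $r\norm M_2/\sqrt n$. By Jensen's inequality,
\begin{equation}\label{eq:cov}
MM^T\preceq\sum_iM_iM_i^T\quad\Longrightarrow\quad w_K(M,r)\le\sum_i w_K(M_i,r).
\end{equation}
In particular $w_K(MN,r)\le\norm N\,w_K(M,r)$. The analogue of (\ref{eq:cov}) holds for any support function.

Let $D$ be an origin-symmetric compact convex set and $\pi_D$ the nearest-point map onto $D$. The point $\pi_D(tx)$ maximizes $\scalar{a,x}-|a|^2/(2t)$ over $a\in D$, and $x-\pi_D(x)$ is an outer normal of $D$ at $\pi_D(x)$. The map $\pi_D$ is odd, $1$-Lipschitz and continuous in $D$, and $\nabla\pi_D\in\PP$ almost everywhere.

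If $a(x)\in D$ and $|a(x)|\le\rho|x|/\sqrt n$ for all $x$, then for $u\ge1$,
\begin{equation}\label{eq:short}
\E\scalar{a(G),MG}\le(1+2/u)\,\E h_{D\cap u\rho\B}(MG).
\end{equation}
Indeed, $a(x)\in(1+\frac{|x|}{u\sqrt n})(D\cap u\rho\B)$, and we integrate in polar coordinates using $\E|G|\ge\sqrt n/2$. We also use Bessel's inequality in the form $\norm{\E f(G)\otimes G}_2^2\le\E|f(G)|^2$.

\subsection{$K$-convexity}

For a symmetric body $D$ put $\ell_D(A)=(\E\norm{AG}_D^2)^{1/2}$. Then $\ell_D(AN)\le\norm N\ell_D(A)$. Since $\Tr(A^TBU)=\E\scalar{AG,BUG}$ for orthogonal $U$,
\begin{equation}\label{eq:trace}
\norm{A^TB}_1\le\ell_D(A)\,\ell_{D^\circ}(B).
\end{equation}
Pisier's bound on the Gaussian Rademacher projection \cite[Theorem 2.5]{Pbook} gives the following. If $\lambda\ge1$ and $e^{-\lambda}\B\subset D\subset e^\lambda\B$, then for every measurable $f:\R^n\to D$,
\begin{equation}\label{eq:Pisier}
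\ell_D\big(\E f(G)\otimes G\big)\le C\lambda .
\end{equation}
This is the essential use of symmetry in the proof.

\subsection{The starting position and the low-$M^*$-estimate}

\begin{theorem}[Paouris--Pathak {\cite[Section 1.4]{PP}}]\label{thm:PP}
Every origin-symmetric convex body in $\R^n$ has a position $K$ such that
\begin{equation}\label{eq:PP}
w_K(I,r),\ w_{K^\circ}(I,r)\le C\sqrt{\log(er)}\qquad\forall r\ge1.
\end{equation}
\end{theorem}

This is Bobkov's maximal Gaussian measure position at volume $1$, dilated by $n^{-1/2}$. Applying Sudakov's inequality to $2K\cap2^{j+1}r\B$ for $j\ge0$, we see from (\ref{eq:PP}) that for $r\ge1$,
\begin{equation}\label{eq:cover}
K\text{ is covered by }\exp\big(Cn\log(er)/r^2\big)\text{ balls of radius $r$ centered in }K,
\end{equation}
and likewise $K^\circ$. This is also proved in \cite{PP}.

The low-$M^*$-estimate of Pajor--Tomczak-Jaegermann \cite{PT} states that for a symmetric body $L$ and uniform $F\in G_{n,n-k+1}$,
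\begin{equation}\label{eq:low}
\mathbb P\big(R(L\cap F)\le C\ell^*(L)/\sqrt k\big)\ge1-e^{-ck}.
\end{equation}

\subsection{Gaussian channels}

Let $v$ be a square-integrable random vector, $\zeta$ another random vector, and $G$ independent of both. Put $\omega_s=\sqrt s\,v+G$ and $v_s=\E[v|\omega_s,\zeta]$. Writing $\mathcal I$ for mutual information, the formula of Guo--Shamai--Verd\'u \cite{GSV} reads
\begin{equation}\label{eq:IMMSE}
\mathcal I(v;\omega_{s_0}|\zeta)=\frac12\int_0^{s_0}\E|v-v_s|^2\,ds\le\frac{s_0}2\,\E|v|^2 .
\end{equation}
If $N$ is a bounded matrix depending only on $\zeta$, then substituting $G=\omega_s-\sqrt s\,v$ gives
\begin{equation}\label{eq:mmse}
\E\scalar{v_s,NN^TG}=\sqrt s\,\big(\E|N^Tv|^2-\E|N^Tv_s|^2\big)=\sqrt s\,\E|N^T(v-v_s)|^2 .
\end{equation}
Finally, we apply Talagrand's transportation inequality \cite{T} conditionally on $\zeta$. If $x$ is Gaussian, one can construct from $(x,\zeta)$ and fresh randomness a Gaussian $x'$ with
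\begin{equation}\label{eq:Tal}
x'\text{ independent of }\zeta,\qquad\E|x-x'|^2\le2\,\mathcal I(x;\zeta).
\end{equation}
The conditional couplings can be chosen measurably \cite[Corollary 5.22]{V}.

\section{An overlap estimate}\label{sec:overlap}

In the following proposition, (\ref{eq:trace}) alone gives $\E\norm T_2^2\le d_Ad_B$. The point is that for small $\theta$ this bound is far from attained.

\begin{proposition}\label{prop:overlap}
Let $D$ be an origin-symmetric convex body and $\Lambda\ge1$. Let $A(x),B(x)$, $x\in\R^n$, be contractions such that for all $x,x'$,
\[
\norm{A(x)-A(x')}_2,\ \norm{B(x)-B(x')}_2\le\Lambda|x-x'|,\qquad\ell_D(A(x))\le d_A,\quad\ell_{D^\circ}(B(x))\le d_B .
\]
Let $\Pi(x),\Pi'(y)$ be Borel families of orthogonal projections, and put $T(x,y)=\Pi(x)A(x)^TB(y)\Pi'(y)$. Assume that for all $x,y$,
\begin{equation}\label{eq:spread}
\E\,T(x,G)T(x,G)^T\preceq\theta I,\qquad\E\,T(G,y)^TT(G,y)\preceq\theta I .
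\end{equation}
Then for independent Gaussian $x,y$,
\[
\E\norm{T(x,y)}_2^2\le C(\theta\Lambda^2)^{1/24}\,d_Ad_B .
\]
\end{proposition}

\begin{proof}
Let $x,y,g$ be independent Gaussians. Write $T=T(x,y)$, $\tilde A=A(x)\Pi(x)$, $\tilde B=B(y)\Pi'(y)$ and $\Delta=d_Ad_B$. Then $T=\tilde A^T\tilde B$, $\norm T\le1$ and $\norm T_1\le\Delta$. Put $q=\E\norm T_4^4$ and $\kappa=q/\Delta\le1$. We may assume $q>0$. By H\"older's inequality, $\E\norm T_2^2\le\Delta^{2/3}q^{1/3}=\kappa^{1/3}\Delta$, so it suffices to prove
\begin{equation}\label{eq:goal}
\theta\Lambda^2\ge c\kappa^8 .
\end{equation}
Define
\[
z=A(x)Tg=\tilde A\tilde A^T\tilde Bg,\qquad w=B(y)T^TTg=\tilde B\tilde B^Tz .
\]
Then $\E|z|^2,\E|w|^2\le\Delta$, $\E\norm z_D^2\le d_A^2$ and $\E|\tilde B^Tz|^2=q$.

\smallskip\noindent
\textbf{Step 1: a noisy observation of $z$ captures its correlation with $w$.}
Let $\omega_s=\sqrt s\,z+G$, $\hat z_s=\E[z|\omega_s]$ and $\check z_s=\E[z|\omega_s,y]$. Apply (\ref{eq:mmse}) with $\zeta=x$ and $N=I$. By Cauchy--Schwarz and Jensen,
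\[
\sqrt s\,\E\big|z-\E[z|\omega_s,x]\big|^2=\E\scalar{\E[\tilde Bg|\omega_s,x],\tilde A\tilde A^TG}\le d_Bd_A=\Delta .
\]
With $\zeta=y$ and $N=\tilde B$ we get in the same way
\begin{equation}\label{eq:dec1}
\sqrt s\,\E|\tilde B^T(z-\check z_s)|^2=\E\scalar{\check z_s,\tilde B\tilde B^TG}\le\Delta .
\end{equation}
Let $s_0=10^4/\kappa^2$. Since $x$ and $y$ are independent, the first bound and (\ref{eq:IMMSE}) give
\[
\mathcal I(y;\omega_{s_0})\le\mathcal I(y;\omega_{s_0}|x)\le\mathcal I(z;\omega_{s_0}|x)\le\Delta\sqrt{s_0}.
\]
On the other hand, again by (\ref{eq:IMMSE}),
\[
\mathcal I(y;\omega_{s_0})=\mathcal I(z;\omega_{s_0})-\mathcal I(z;\omega_{s_0}|y)=\frac12\int_0^{s_0}\E|\check z_s-\hat z_s|^2\,ds .
\]
Hence some $s\in[s_0/2,s_0]$ satisfies $\E|\check z_s-\hat z_s|^2\le4\Delta/\sqrt{s_0}=q/25$. For this $s$, the bound (\ref{eq:dec1}) gives $\E|\tilde B^T(z-\check z_s)|^2\le q/50$, so that $\E|\tilde B^T(z-\hat z_s)|^2\le q/4$. Fix this $s$, and write $\omega=\omega_s$, $\hat z(\omega)=\E[z|\omega]$, $\hat w(\omega)=\E[w|\omega]$. Then
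\begin{equation}\label{eq:dec}
\E\scalar{\hat z,\hat w}=\E\scalar{\hat z,w}=\E\scalar{\tilde B^T\hat z,\tilde B^Tz}\ge q/2 .
\end{equation}

\smallskip\noindent
\textbf{Step 2: superposition.}
Let $m=\lceil48/\kappa^2\rceil$ and $e^2=4\theta\Lambda^2m^2s_0\Delta$ (within this proof $e\ge0$ denotes this error). We construct i.i.d.\ pairs $\xi_j=(\omega_j,\eta_j)$, $j\le m$, where $\omega_j$ is a copy of $\omega$ and $\eta_j$ is an independent random sign. On the same space we construct a random vector $Z=Z_0+Z_1$ with
\begin{equation}\label{eq:super}
\E\norm Z_D^2\le d_A^2,\quad\E[Z_0|\xi_j]=\eta_j\hat z(\omega_j),\quad\E|Z_0|^2\le m\Delta,\quad\E|Z_1|^2\le e^2 .
\end{equation}
The coupling is sequential, in the manner of Marton \cite{Ma}. Start with a Gaussian $x_0$. Given $\omega_{<j}=(\omega_1,\dots,\omega_{j-1})$, use (\ref{eq:Tal}) to couple $x_0$ with a Gaussian $x_j$ independent of $\omega_{<j}$. Draw fresh Gaussians $y_j,g_j,G_j$, and set
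\[
T_j=T(x_j,y_j),\qquad z_j=A(x_j)T_jg_j,\qquad\omega_j=\sqrt s\,z_j+G_j .
\]
The $\omega_j$ are independent copies of $\omega$. By (\ref{eq:IMMSE}),
\[
\mathcal I(x_0;\omega_j|\omega_{<j})\le\mathcal I(z_j;\omega_j|\omega_{<j})\le s_0\Delta/2 .
\]
The chain rule and (\ref{eq:Tal}) therefore give $\E|x_0-x_j|^2\le ms_0\Delta$.

Take the signs $\eta_j$ independent of everything so far. Define
\[
Q_0=I,\qquad Q_j=Q_{j-1}^{1/2}(I-T_jT_j^T)Q_{j-1}^{1/2}\in\PP,\qquad\Gamma=\sum_{j=1}^m\eta_jQ_{j-1}^{1/2}T_jg_j .
\]
The conditional covariance of the $j$-th summand of $\Gamma$ is $Q_{j-1}-Q_j$. Computing the characteristic function by successive conditioning, we see that for a fresh Gaussian $g'$, the vector $\Gamma+Q_m^{1/2}g'$ is a standard Gaussian independent of $x_0$. By Jensen's inequality, $Z:=A(x_0)\Gamma$ satisfies the first bound in (\ref{eq:super}).

Let $Z_0=\sum_j\eta_jz_j$. It has the second and third properties in (\ref{eq:super}). The remainder is
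\[
Z_1=\sum_j\eta_jE_jT_jg_j,\qquad E_j=A(x_0)Q_{j-1}^{1/2}-A(x_j).
\]
The matrix $E_j$ is determined before $y_j$ is drawn, so (\ref{eq:spread}) gives $\E|Z_1|^2\le\theta\sum_j\E\norm{E_j}_2^2$. Moreover,
\[
\norm{E_j}_2\le\norm{I-Q_{j-1}^{1/2}}_2+\Lambda|x_0-x_j|,\qquad\norm{I-Q_{j-1}^{1/2}}_2^2\le\Tr(I-Q_{j-1})\le\sum_{i<j}\norm{T_i}_2^2 .
\]
Thus $\E\norm{E_j}_2^2\le2m\Delta+2\Lambda^2ms_0\Delta$, which completes the proof of (\ref{eq:super}).

On another probability space, repeat the construction with the $y_j$ coupled to a single $y_0$ and with $x_j$ fresh. Keep the definition of $\omega_j$, but build the vectors from $B$ and $T_j^TT_j$ in place of $A$ and $T_j$. We have $(T^TT)^2\preceq T^TT$, so the second condition in (\ref{eq:spread}) applies. We obtain $W=W_0+W_1$ satisfying (\ref{eq:super}) with $D^\circ,d_B,\hat w$ in place of $D,d_A,\hat z$.

\smallskip\noindent
\textbf{Step 3: pairing.}
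The sequence $\xi=(\xi_j)_{j\le m}$ has the same product law in both constructions. Denote conditional expectation given $\xi$ by a bar, and regard $\bar Z,\bar W$ as functions on this product space. Form $\xi'$ by keeping each $\xi_j$ with probability $p=\kappa/4$ and resampling it otherwise. By (\ref{eq:super}),
\[
\E\scalar{\bar Z(\xi),\bar W(\xi')}\le\Delta .
\]
Now expand $\bar Z_0,\bar W_0$ in their Hoeffding decompositions. Resampling multiplies the components of order $i$ by $p^i$. The means vanish, and the first-order components are $\eta_j\hat z(\omega_j)$ and $\eta_j\hat w(\omega_j)$. By (\ref{eq:dec}),
\[
\E\scalar{\bar Z_0(\xi),\bar W_0(\xi')}\ge pm\,q/2-p^2m\Delta=m\kappa^2\Delta/16\ge3\Delta .
\]
It follows that $2\Delta\le2e\sqrt{m\Delta}+e^2$, whence $e^2>\Delta/(4m)$. In other words $16\theta\Lambda^2m^3s_0>1$, which gives (\ref{eq:goal}).
\end{proof}

\section{The long vectors of a body and of its polar}\label{sec:split}

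Throughout this section $K$ satisfies (\ref{eq:PP}) and $\lambda\ge\lambda_0$. Here $\lambda_0$ is a large universal constant, chosen in particular so that $(2\lambda)^{500}\le e^\lambda$.

\subsection{Separation}

We bound the growth of the width between the radii $\lambda^{500}$ and $e^\lambda$ by a positive matrix, and show that the matrices of $K$ and $K^\circ$ are almost disjoint. No attempt is made to optimize the exponents. The study of Gaussian widths through metric projections is not new; see \cite{Ch,PZ}.

\begin{proposition}\label{prop:split}
There are continuous maps $\bA=\bA_\lambda$ and $\bB=\bB_\lambda$, from contractions to positive semi-definite matrices, with the following properties.

\emph{(a)} For every contraction $M$,
\[
w_K(M,e^\lambda)\le w_K(M,\lambda^{500})+n^{-1/2}\Tr\big(MM^T\bA(M)\big)+C/\lambda ,
\]
and the same holds with $K^\circ,\bB$ in place of $K,\bA$.

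\emph{(b)} For all contractions $M_1,M_2,M_1',M_2'$ there is $Q\in\PP$ with
\[
\Tr Q\big(\bA(M_1)+\bA(M_2)\big)+\Tr(I-Q)\big(\bB(M_1')+\bB(M_2')\big)\le C\sqrt n/\lambda .
\]
\end{proposition}

\begin{proof}
Let $D=\conv(K\cap e^\lambda\B,e^{-\lambda}\B)$, so that $D^\circ=\conv(K^\circ,e^{-\lambda}\B)\cap e^\lambda\B$. Both bodies lie between $e^{-\lambda}\B$ and $e^\lambda\B$. We have
\begin{equation}\label{eq:D}
K\cap e^\lambda\B\subset D,\qquad D\cap r\B\subset\big(K\cap(r+1)\B\big)+e^{-\lambda}\B,\qquad\ell^*(D)\le\lambda\sqrt n,
\end{equation}
and the same holds for $K^\circ,D^\circ$. We construct $\bA$ from $D$; the map $\bB$ is constructed from $D^\circ$ in the same way.

Put $\sigma=\lambda^{-3}$, $\varrho=\sqrt{1-\sigma^2}$ and $\tilde M=(\sigma^2I+\varrho^2MM^T)^{1/2}$. Then $\sigma I\preceq\tilde M\preceq I$ and $MM^T\preceq\tilde M^2\preceq MM^T+\sigma^2I$. For $t>0$ define
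\[
a_t(x)=\pi_D(t\tilde Mx),\qquad A_t(x)=\E\,(\nabla\pi_D)\big(t\tilde M(\varrho x+\sigma G)\big)\in\PP .
\]
Gaussian integration by parts gives
\begin{equation}\label{eq:parts}
\sigma t\,A_t(x)\tilde M=\E\,a_t(\varrho x+\sigma G)\otimes G .
\end{equation}
Since $a_t$ is $t$-Lipschitz with values in $D$, Bessel's inequality and (\ref{eq:Pisier}) yield
\begin{equation}\label{eq:At}
\norm{A_t(x)-A_t(x')}_2\le\lambda^6|x-x'|,\qquad\ell_D(A_t(x))\le C\lambda^7/t .
\end{equation}
Another integration by parts gives
\begin{equation}\label{eq:trA}
t\Tr\big(\tilde M\,\E A_t(G)\big)=\E\scalar{a_t(G),G}\le\lambda\sqrt n .
\end{equation}
Let $t_i=2^i\lambda^{470}/\sqrt n$ and $i_1=\lceil3\lambda\rceil$, and set
\[
\bA(M)=\sum_{i=1}^{i_1}t_i\,\E A_{t_i}(G)^2 .
\]
This is continuous in $M$ by (\ref{eq:parts}). By (\ref{eq:trA}), $\Tr\bA(M)\le4\lambda^2\sqrt n/\sigma$.

\smallskip\noindent
\textbf{Proof of (a).}
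Let $V(t)=\E\max_{a\in D}\big(\scalar{a,\tilde MG}-|a|^2/(2t)\big)$. The maximizer is $a_t(G)$. Using it as a competitor for $V(t/2)$ gives
\[
V(t)-V(t/2)\le\E|a_t(G)|^2/(2t).
\]
At the last scale, $R(D)\le e^\lambda$ gives
\[
\sqrt n\,w_K(M,e^\lambda)\le\E h_D(\tilde MG)\le V(t_{i_1})+\sqrt n/\lambda .
\]
At the first scale, $|a_{t_0}(x)|\le\lambda^{470}|x|/\sqrt n$. Using (\ref{eq:short}) with $u=\lambda^2$, and then (\ref{eq:cov}) and (\ref{eq:D}),
\[
V(t_0)\le(1+2\lambda^{-2})\,\E h_{D\cap\lambda^{472}\B}(\tilde MG)\le\sqrt n\,w_K(M,\lambda^{500})+C\sqrt n/\lambda .
\]

To bound the increments, expand the odd map $a_t=\sum_{l\ge1}f_l$ in Hermite polynomials, and let $c_l=\E|f_l(G)|^2$. We have $(\nabla\pi_D)^2\preceq\nabla\pi_D$ and $\tilde M^2\preceq\tilde M$, so (\ref{eq:trA}) gives
\[
\sum_l l\,c_l=\E\norm{\nabla a_t(G)}_2^2\le t\lambda\sqrt n .
\]
The matrix $tA_t\tilde M$ is the Ornstein--Uhlenbeck smoothing of $\nabla a_t$, and hence
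\[
\sum_l l\varrho^{2(l-1)}c_l=t^2\Tr\big(\tilde M^2\,\E A_t(G)^2\big).
\]
Since $1\le\varrho^{2(l-1)}+(l-1)\sigma^2$, it follows that
\[
\E|a_t(G)|^2/t\le t\Tr\big(\tilde M^2\,\E A_t(G)^2\big)+\sigma^2\lambda\sqrt n .
\]
Sum over $t=t_1,\dots,t_{i_1}$, and use $\tilde M^2\preceq MM^T+\sigma^2I$ and $\sigma^2\Tr\bA(M)\le4\sqrt n/\lambda$. This proves (a).

\smallskip\noindent
\textbf{Proof of (b).}
Re-index the two sums in (b) as $\sum_it_i\,\E A_i(G)^2$ and $\sum_jt_j'\,\E B_j(G)^2$. Each has at most $8\lambda$ terms, and $\sum_i1/t_i$ and $\sum_j1/t_j'$ are at most $2\sqrt n\lambda^{-470}$.

Put $\theta=\lambda^{-450}$ and $\bar B=\sum_j\E B_j(G)^2$. Let $\Pi_i(x)$ be the spectral projection of $A_i(x)\bar BA_i(x)$ for the interval $[0,\theta]$. Define $\Pi_j'(y)$ symmetrically. By (\ref{eq:trace}) and (\ref{eq:At}),
\[
\norm{A_i(x)B_j(y)}_2^2\le\norm{A_i(x)B_j(y)}_1\le C\lambda^{14}/(t_it_j').
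\]
Consequently
\[
\operatorname{rank}\big(I-\Pi_i(x)\big)\le\theta^{-1}\Tr\big(A_i(x)\bar BA_i(x)\big)\le C\lambda^{-6}\sqrt n/t_i .
\]
Split the first sum as $\bA'+\bA''$, where $\bA'=\sum_it_i\,\E(A_i\Pi_iA_i)(G)$, and split the second as $\bB'+\bB''$ in the same way. All four matrices are positive semi-definite. By the rank bound, $\Tr\bA'',\Tr\bB''\le C\sqrt n/\lambda$.

By the choice of the projections, each $T_{ij}(x,y)=\Pi_i(x)A_i(x)B_j(y)\Pi_j'(y)$ satisfies (\ref{eq:spread}). Proposition \ref{prop:overlap} with $\Lambda=\lambda^6$ gives
\[
\Tr(\bA'\bB')=\sum_{i,j}t_it_j'\,\E\norm{T_{ij}}_2^2\le C\lambda^2\lambda^{14}\lambda^{-438/24}\le C\lambda^{-2}.
\]
Let $Q$ be the spectral projection of $\bA'$ for $[0,1/(\lambda\sqrt n)]$. Then $\Tr Q\bA'\le\sqrt n/\lambda$. Also $I-Q\preceq\lambda\sqrt n\,\bA'$, so that $\Tr(I-Q)\bB'\le C\sqrt n/\lambda$.
\end{proof}

\subsection{Extrapolation to larger radii}

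We next show that a width which is small at radius $e^\lambda$ grows slowly beyond it, after a small correction of the matrix. The comparison of a martingale with a Gaussian used below follows \cite{EL,BK,PP}.

Let $\delta=e^{-\lambda/4}$, $\rho=e^{\lambda/2}$ and $t=\rho/\sqrt n$. For $M,N\in\PP$ define
\[
\bar H=\E(\nabla\pi_{NMK})(tG)=t^{-1}\E\,\pi_{NMK}(tG)\otimes G,\qquad\Psi_{K,\lambda}(M,N)=(I-\bar H/\delta)_+^{1/2}.
\]
The map $\Psi_{K,\lambda}:\PP^2\to\PP$ is continuous.

\begin{proposition}\label{prop:extra}
If $N=\Psi_{K,\lambda}(M,N)$, then $\norm{I-N}_2\le\sqrt n\,e^{-\lambda/10}$ and
\[
w_K(MN,r)\le C\big(1+w_K(M,e^\lambda)\big)\sqrt{1+\frac{\log r}\lambda}\qquad\forall r\ge1 .
\]
\end{proposition}

\begin{proof}
Write $D=NMK$ and $\gamma=1+w_K(M,e^\lambda)\le C\sqrt\lambda$. If $Nv=0$, then $v\perp D$, so $\bar Hv=0$, and the fixed-point equation gives $Nv=v$. Thus $N$ is invertible. It follows that $\bar H=\delta(I-N^2)\preceq\delta I$.

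Cover $K$ as in (\ref{eq:cover}) by $\nu$ balls of radius $e^\lambda$. This writes $D\cap\rho\B$ as a union of $\nu$ subsets of $\rho\B$. Each lies in a translate of $2NM(K\cap e^\lambda\B)$, and so has Gaussian width at most $2\gamma\sqrt n$. By Gaussian concentration,
\[
\ell^*(D\cap\rho\B)\le2\gamma\sqrt n+\rho\sqrt{2\log\nu}\le C\gamma\sqrt n .
\]
Let $a(x)=\pi_D(tx)$. By (\ref{eq:short}),
\[
t\Tr\bar H=\E\scalar{a(G),G}\le C\gamma\sqrt n .
\]
Therefore $\norm{I-N}_2^2\le\Tr(I-N^2)\le C\gamma ne^{-\lambda/4}\le ne^{-\lambda/5}$.

The vector $\xi(x)=x-a(x)/t$ is an outer normal of $D$ at $a(x)$. Hence $h_D(\xi(x))\le\scalar{a(x),x}$, and $\E h_D(\xi(G))\le C\gamma\sqrt n$. Let $\beta^1,\dots,\beta^m$ be independent Brownian motions in $\R^n$, and put
\[
X_s=\sum_{i=1}^m\E[\xi(\beta_1^i)|\beta_s^i],\qquad H_s^i=\E[(\nabla\pi_D)(t\beta_1^i)|\beta_s^i]\in\PP .
\]
Then $X_0=0$ and $dX_s=\sum_i(I-H_s^i)\,d\beta_s^i$. With $E_s=(\frac1m\sum_iH_s^i-\frac14I)_+$ we have
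\[
\sum_i(I-H_s^i)^2\succeq\frac m2I-2mE_s .
\]
For fixed $s$ the matrices $H^i_s$ are independent with mean $\bar H$, so $\E\,\delta^{-H_s^i}\preceq I+\bar H/\delta\preceq2I$. The Golden--Thompson inequality, used as in \cite{AW}, gives
\[
\E\norm{E_s}_2^2\le\delta^{m/4}\,\E\Tr\delta^{-\sum_iH_s^i}\le n(2\delta^{1/4})^m\le ne^{-\lambda m/20}.
\]

Let $h$ be the support function of $NM(K\cap r\B)$. It is $r$-Lipschitz and $h\le h_D$. Put $h_s(y)=\E h(y+\sqrt{(1-s)m/2}\,G)$. Then $\nabla^2h_s\succeq0$, and by Bessel's inequality $\norm{\nabla^2h_s}_2\le r/\sqrt{(1-s)m/2}$. It\^o's formula for $h_s(X_s)$ now yields
\[
\sqrt{m/2}\;\E h(G)\le\E h(X_1)+m\int_0^1\E\Tr\big(\nabla^2h_s(X_s)E_s\big)\,ds\le Cm\gamma\sqrt n+C\sqrt{mn}\;re^{-\lambda m/40}.
\]
Choose $m=\lceil40\log(er)/\lambda\rceil$, and note that $\E h(G)=\sqrt n\,w_K(MN,r)$.
\end{proof}

\section{Construction of the position}\label{sec:position}

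\begin{proof}[Proof of Theorem \ref{thm:width}]
By Theorem \ref{thm:PP} we may assume (\ref{eq:PP}). Let $\lambda_j=2^j\lambda_0$ and $r_j=\lambda_j^{500}$. Let $J\ge0$ be minimal with $\lambda_J\ge\eps^{-3/2}$, so that $\lambda_J\le C\eps^{-3/2}$.

\smallskip\noindent
\textbf{The fixed point.}
The unknowns are $P_j,N_j,N_j'\in\PP$ for $0\le j\le J$. Write $P_j'=I-P_j$, and define
\[
Y=I+\sum_{j=0}^J\lambda_j^{1/2}P_jN_j^2P_j,\qquad Y'=I+\sum_{j=0}^J\lambda_j^{1/2}P_j'(N_j')^2P_j',
\]
\[
Z=P_J(Y')^{-1/2},\qquad Z'=P_J'Y^{-1/2}.
\]
Set $M_j=P_jZ$ and $M_j'=P_j'Z'$ for $j<J$, and set $M_J=Z$, $M_J'=Z'$. For every $j$ we have $M_jM_j^T\preceq P_j$ and $M_j'(M_j')^T\preceq P_j'$. Let
\[
\Phi_j=\bA_{\lambda_j}(P_j)+\bA_{\lambda_j}(M_j)-\bB_{\lambda_j}(P_j')-\bB_{\lambda_j}(M_j').
\]
Let $\pi_\PP$ be the nearest-point map onto $\PP$ in the Hilbert--Schmidt norm. The map
\[
(P_j,N_j,N_j')_j\mapsto\big(\pi_\PP(P_j-\Phi_j),\ \Psi_{K,\lambda_j}(P_j,N_j),\ \Psi_{K^\circ,\lambda_j}(P_j',N_j')\big)_j
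\]
is continuous on the compact convex set $\PP^{3(J+1)}$. By Brouwer's theorem it has a fixed point, which we use from now on.

At the fixed point, $P_j$ minimizes $\Tr(Q\Phi_j)$ over $Q\in\PP$. So the inequality of Proposition \ref{prop:split}(b), for the four contractions appearing in $\Phi_j$, holds with $Q=P_j$. Part (a) then gives
\begin{equation}\label{eq:step}
w_K(M,e^{\lambda_j})\le w_K(M,r_j)+C/\lambda_j\qquad\text{for }M=P_j,\,M_j .
\end{equation}
The same holds for $K^\circ$ with $M=P_j',M_j'$. The roles of $K$ and $K^\circ$ are symmetric, so we prove the next two estimates only for $K$.

\smallskip\noindent
\textbf{Estimate of $Y$.}
By (\ref{eq:step}) and (\ref{eq:PP}), $w_K(P_j,e^{\lambda_j})\le C\sqrt{\log\lambda_j}$. Proposition \ref{prop:extra} and (\ref{eq:cov}) give, for all $r\ge1$,
\begin{align}
w_K(Y^{1/2},r)&\le C\sqrt{\log(er)}+C\sum_{j=0}^J\lambda_j^{1/4}\sqrt{\log\lambda_j}\,\Big(1+\sqrt{\frac{\log r}{\lambda_j}}\Big)\notag\\
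&\le C\sqrt{\log(er)}+C\lambda_J^{1/4}\sqrt{\log\lambda_J}\le C\eps^{-1/2}r^\eps .\label{eq:Y}
\end{align}

\smallskip\noindent
\textbf{Estimate of $Z$.}
For each $i$ write
\[
P_i'(Y')^{-1/2}=N_i'P_i'(Y')^{-1/2}+(I-N_i')P_i'(Y')^{-1/2}.
\]
By the definition of $Y'$, the first term has operator norm at most $\lambda_i^{-1/4}$. By Proposition \ref{prop:extra}, the second has Hilbert--Schmidt norm at most $\sqrt n\,e^{-\lambda_i/10}$. For $j<J$ we have
\[
Z-M_j=P_j'(Y')^{-1/2}-P_j'P_J'(Y')^{-1/2}.
\]
Using the decomposition with $i=j$ and $i=J$, we obtain
\[
\tau_j:=w_K(Z-M_j,r_{j+1})\le C\lambda_j^{-1/4}\sqrt{\log\lambda_j}+2r_{j+1}e^{-\lambda_j/10},
\]
so that $\sum_j\tau_j\le C$. Since $r_{j+1}\le e^{\lambda_j}$, the triangle inequality and (\ref{eq:step}) give
\[
w_K(Z,r_{j+1})\le w_K(M_j,r_j)+\tau_j+C/\lambda_j\le w_K(Z,r_j)+2\tau_j+C/\lambda_j .
\]
Sum over $j<J$, starting from $w_K(Z,r_0)\le r_0\le C$, and then apply (\ref{eq:step}) to $M_J=Z$. We get $w_K(Z,e^{\lambda_J})\le C$.

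If $r>e^{\lambda_J}$, then $\eps\log r\ge(\log r)^{1/3}$, and (\ref{eq:PP}) gives $w_K(Z,r)\le C\sqrt{\log(er)}\le Cr^\eps$. Thus
\begin{equation}\label{eq:Z}
w_K(Z,r)\le Cr^\eps\qquad\forall r\ge1 .
\end{equation}

\smallskip\noindent
\textbf{The position.}
Put
\[
\Sigma=\eps^{-1/2}ZZ^T+\eps^{1/2}Y,\qquad\Sigma'=\eps^{-1/2}Z'(Z')^T+\eps^{1/2}Y'.
\]
We have $I=P_J+P_J'=Z(Y')^{1/2}+Y^{1/2}(Z')^T$. By Cauchy--Schwarz, $\scalar{u,v}^2\le\scalar{\Sigma u,u}\scalar{\Sigma'v,v}$ for all $u,v$. That is, $\Sigma^{-1}\preceq\Sigma'$.

Let $S=\Sigma^{1/2}$. By (\ref{eq:cov}), (\ref{eq:Y}), (\ref{eq:Z}) and their counterparts for $K^\circ$,
\[
w_K(S,r),\ w_{K^\circ}(S^{-1},r)\le C\eps^{-1/4}r^\eps\qquad\forall r\ge1 .
\]
Since $I\preceq Y\preceq C\lambda_J^{1/2}I$, both $\norm S$ and $\norm{S^{-1}}$ are at most $C\eps^{-1/4}$. Hence $\bar K=SK$ satisfies $\bar K\cap\rho\B\subset S(K\cap C\eps^{-1/4}\rho\B)$, and similarly for $\bar K^\circ=S^{-1}K^\circ$. As $(C\eps^{-1/4})^\eps$ is bounded, the theorem follows.
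\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main1}]
Apply Theorem \ref{thm:width} with $\eps=\alpha-1/2$, and let $\rho=C_1\eps^{-1/4}(n/k)^\alpha$ with $C_1\ge1$. Since $\alpha(1-\eps)\ge1/2$, we have $\rho^{1-\eps}\ge c\sqrt{C_1}\,\eps^{-1/4}\sqrt{n/k}$. For $L=\bar K,\bar K^\circ$ this gives
\[
\ell^*(L\cap\rho\B)\le CC_1^{-1/2}\rho\sqrt k .
\]
If $C_1$ is a large enough constant, (\ref{eq:low}) shows that $R(L\cap\rho\B\cap F)<\rho$ with probability at least $1-e^{-ck}$. On this event $R(L\cap F)<\rho$ by convexity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MM}]
Take $\eps=1/(2\log(en))$. The case $k=1$ of the preceding proof shows that $\bar K,\bar K^\circ\subset Cn\B$. Theorem \ref{thm:width} with $\rho=Cn$ then gives $\ell^*(\bar K),\ell^*(\bar K^\circ)\le C\sqrt n\,\log^{1/4}(en)$.
\end{proof}

\section{Random Quotient-of-Subspace Theorem and optimality}\label{sec:QS}

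\subsection{The upper bound}

The passage from sections to quotients of subspaces is that of \cite{MY}.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
In John's position both distances are at most $\sqrt n$. For the other bound, suppose that $\bar K$ satisfies (\ref{eq:typical}), and put $\rho=\bar P_\alpha(n/k)^\alpha$. The subspaces $F$ and $F'=F^\perp\oplus E$ are each uniform in $G_{n,n-k+1}$. So with probability at least $1-2e^{-ck}$,
\[
\bar K\cap F\subset\rho\B\qquad\text{and}\qquad\bar K^\circ\cap F'\subset\rho\B .
\]
The first inclusion gives $P_E(\bar K\cap F)\subset\rho\B$. By the second, every $v\in E$ with $|v|\le1/\rho$ equals $P_{F'}x$ for some $x\in\bar K$. Then $x-v\in(F')^\perp\subset F$, so $x\in F$ and $P_Ex=v$. Therefore
\begin{equation}\label{eq:QS}
d_G\big(P_E(\bar K\cap F)\big)\le\bar P_\alpha^2(n/k)^{2\alpha}.
\end{equation}
The body $(P_F\bar K)\cap E$ is the polar in $E$ of $P_E(\bar K^\circ\cap F)$, so it obeys the same bound with the same probability. Now use Theorem \ref{thm:main1} with $\alpha=\frac12+\frac1{2\log(en/k)}$.
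\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
Let $K\subset R\B$ be an origin-symmetric convex body. Let $\xi$ be a random point of $K$ with
\[
\E\,\xi\otimes\xi=\frac{R^2}nI,\qquad\E e^{\scalar{\xi,p}}\le e^{R^2|p|^2/m}\quad\forall p\in\R^n .
\]
Suppose that $H$ has codimension at most $k$, where $1\le k\le cm$, and that $\Pi$ is an orthogonal projection of rank at least $n/4$. Then $|\Pi x|\ge R/32$ for some $x\in K\cap H$.
\end{lemma}

\begin{proof}
Lift a $\frac1{32}$-net of the image of $K$ in $\R^n/H$. We obtain $\mathcal N\subset K$ with $|\mathcal N|\le65^k$ and $K\subset\mathcal N+\frac1{32}K+3(K\cap H)$. If the claim fails, then $|\Pi(\xi-p)|\le R/8$ for some $p\in\mathcal N$, and hence $\scalar{\xi,\Pi p}\ge|\Pi\xi|^2-R^2/8$. Taking expectations and using the subgaussian bound,
\[
R^2/8\le\E\max_{p\in\mathcal N}\scalar{\xi,\Pi p}\le2R^2\sqrt{k\log(65)/m}.
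\]
This is false when $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix a small constant $c_1$. Let $a$ be the largest positive integer with $2a^2\log a\le n$ and $a\le c_1n/k$. If there is no such $a\ge3$, then $\mathcal D(n,k)\le C$ and there is nothing to prove. Otherwise put $b=\lceil a\log a\rceil$, $s=\lfloor n/(ab)\rfloor$ and $n_0=abs\ge n/2$. By the maximality of $a$, $\sqrt{ab}\ge c\,\mathcal D(n,k)$. Define
\[
X_0=\ell_2^s\big(\ell_\infty^a(\ell_1^b)\big),\qquad X=X_0\oplus_2\ell_2^{n-n_0}.
\]
We view an element of $X_0$ as $s$ matrices, each with $a$ rows of length $b$. Its unit ball $K_0$ has $R(K_0)=\sqrt a$ and $R(K_0^\circ)=\sqrt b$.

Let $\xi\in K_0$ have a single entry $\pm s^{-1/2}$ in each row, with independent uniform locations and signs. For $p\in\R^b$,
\[
\frac1b\sum_i\cosh p_i\le1+\frac{\cosh|p|-1}b\le\exp\Big(\frac{2|p|^2}{\log b}\Big),
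\]
as one checks separately for $|p|\le\frac12\log b$ and $|p|>\frac12\log b$. So Lemma \ref{lem:lower} applies to $K_0$ with $m=\frac12sa\log b$.

For $K_0^\circ$, choose one uniform row in each of the $s$ matrices, independently, and fill it with independent entries $\pm s^{-1/2}$. The lemma applies with $m=2sb$. Both values of $m$ are at least $n/(8a)\ge k/(8c_1)$. So for small $c_1$ the condition $k\le cm$ holds, and also $k\le n_0/2$.

Let $Y=E/E_0$ be a quotient of a subspace of $X$ with $\dim Y\ge n-k$, and let $d=d_{BM}(Y,\ell_2^{\dim Y})$. Identify $Y$ and $Y^*$ with $H=E\cap E_0^\perp$ through the scalar product. On $H$ we have $\norm\cdot_Y\le\norm\cdot_X$ and $\norm\cdot_{Y^*}\le\norm\cdot_{X^*}$. Hence there is a positive-definite $U$ on $H$ with
\[
|Ux|\le\norm x_X,\qquad|U^{-1}y|\le d\norm y_{X^*}\qquad\forall x,y\in H .
\]
The subspace $H_0=H\cap\R^{n_0}$ has codimension at most $k$ in $\R^{n_0}$. Let $t^2$ be a median eigenvalue of the quadratic form $|Ux|^2$ on $H_0$. Let $\Pi_1$ and $\Pi_2$ be its spectral projections for $[t^2,\infty)$ and $[0,t^2]$; both have rank at least $n_0/4$. For $x\in K_0\cap H_0$ and $y\in K_0^\circ\cap H_0$,
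\[
t|\Pi_1x|\le|Ux|\le1,\qquad|\Pi_2y|^2\le|U^{-1}y|\,|U\Pi_2y|\le d\,t\,|\Pi_2y| .
\]
Thus $d\ge|\Pi_1x||\Pi_2y|$. Choosing $x$ and $y$ by Lemma \ref{lem:lower} gives $d\ge\sqrt{ab}/32^2$.
\end{proof}

It remains to prove the optimality in Theorem \ref{thm:main1}. Take $k$ large and $n=\lceil2ke^{1/(\alpha-1/2)}\rceil$, and let $X$ be the space given by Theorem \ref{thm:lower} for $n$ and $2k$. If its unit ball has a position satisfying (\ref{eq:typical}), then (\ref{eq:QS}) holds for some flag, and so
\[
\bar P_\alpha^2(n/k)^{2\alpha}\ge c\,\frac nk\sqrt{\log(n/k)} .
\]
This gives $\bar P_\alpha\ge c(\alpha-1/2)^{-1/4}$.

\end{document}
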